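\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\br}{\mathbf{r}}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A Banach space with sharp metric cotype\\ that contains all spaces of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
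\subjclass[2020]{46B85, 46B07, 51F30, 05C48}

\begin{abstract}
We construct a separable reflexive Banach space $X$ into which every metric space of bounded geometry embeds coarsely, and which satisfies the metric cotype $q$ inequality at the optimal scale $m\asymp n^{1/q}$ for every $q>2$. Thus $X$ contains coarsely every finitely generated group and every sequence of bounded degree graphs, but no $\ell_p$ with $p>2$. In particular, a Banach space that is not coarsely universal need not admit an expander sequence. We also show that every metric space of bounded geometry is coarsely equivalent to one with sharp metric cotype $2$, so this invariant alone cannot decide the bounded geometry form of Gromov's question on embeddings into Hadamard spaces. Finally, there is a Banach space that is not coarsely universal and has sharp metric cotype $q$ for no $q$. The main tool is a nonlinear smoothing and approximation scheme based on trimmed means.
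\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $q\in[2,\infty)$. Following Mendel and Naor~\cite{MN08}, a metric space $(\M,d)$ has metric cotype $q$ if there is $\Gamma>0$ such that to each $n\in\N$ there corresponds an even integer $m$ for which all $f:\Z_m^n\to\M$ satisfy
\begin{equation}\label{eq:def}
\sum_{j=1}^n\E_x\Big[d\Big(f\Big(x+\frac m2e_j\Big),f(x)\Big)^q\Big]\le \Gamma^qm^q\,\E_{x,\e}\Big[d\big(f(x+\e),f(x)\big)^q\Big].
\end{equation}
Here $x\in\Z_m^n$ and $\e\in\{-1,0,1\}^n$ are uniformly distributed, and $e_1,\ldots,e_n$ is the coordinate basis. A normed space $X$ has Rademacher cotype $q$ if there is $C<\infty$ such that
\begin{equation}\label{eq:rad}
\Big(\sum_{j=1}^n\|x_j\|_X^q\Big)^{1/q}\le C\,\E_\e\Big\|\sum_{j=1}^n\e_jx_j\Big\|_X
\end{equation}
for all $n$ and all $x_1,\ldots,x_n\in X$. By Kahane's inequality and the contraction principle, this is equivalent to the customary formulation with random signs. The two notions of cotype agree for Banach spaces~\cite{MN08}.

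The geometric strength of~\eqref{eq:def} depends on the size of $m$. If $\M$ has at least two points then necessarily $m\ge n^{1/q}/\Gamma$~\cite[Lemma~2.3]{MN08}. One says that $\M$ has \emph{sharp} metric cotype $q$ if~\eqref{eq:def} holds with $m=O(n^{1/q})$. For arbitrary Banach spaces, Giladi, Mendel and Naor proved the following.

\begin{theorem}[\cite{GMN11}]\label{thm:GMN}
If a Banach space satisfies~\eqref{eq:rad}, then it satisfies~\eqref{eq:def} for every $m\ge 6n^{1+1/q}$ that is divisible by $4$, with $\Gamma$ depending only on $q$ and $C$.
\end{theorem}

They also conjectured that Rademacher cotype $q$ always implies sharp metric cotype $q$. This holds for spaces of nontrivial type~\cite{MN08}, and it was recently proved for $L_1$ by Cheng, Wang and Xiang~\cite{CWX26} and for the trace class $S_1$ by Jiao, Luo and Wu~\cite{JLW26}. In general it is false: Cheng and Liu~\cite{CL26} found a Banach space of finite cotype that contains every separable metric space coarsely, and such a space has sharp metric cotype $q$ for no $q$. So sharp metric cotype is a strictly stronger property than finite cotype, and one wants to know what it says about coarse geometry.

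Recall that $f:\M\to\M'$ is a coarse embedding if $\alpha(d(u,v))\le d'(f(u),f(v))\le\beta(d(u,v))$ for all $u,v$, where $\alpha,\beta$ are nondecreasing and $\alpha(t)\to\infty$. A space is coarsely universal if every locally finite metric space embeds coarsely into it. Sharp metric cotype excludes coarse universality, because it excludes the tori $\Z_m^n$ with the $\ell_\infty$ metric when $n\ge m^q\to\infty$. These graphs have unbounded degrees. In geometric group theory and index theory one needs obstructions of \emph{bounded geometry}, meaning that for each $r$ the balls of radius $r$ have uniformly bounded cardinality. For spaces of nontrivial type, for $L_1$ and for $S_1$, such obstructions are supplied by expanders~\cite{Laf09,Mat97,Oza04}. Our main result is that sharp metric cotype does not produce any obstruction of bounded geometry.

\begin{theorem}\label{thm:main}
There is a separable reflexive Banach space $X$ with the following two properties.
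\begin{enumerate}
\item Every metric space of bounded geometry embeds coarsely into $X$.
\item For every $q>2$, every $n\in\N$, every $m$ divisible by $4$ and every $f:\Z_m^n\to X$,
\begin{equation}\label{eq:main}
\sum_{j=1}^n\E_x\Big\|f\Big(x+\frac m2e_j\Big)-f(x)\Big\|_X^q\lesssim_q (n+m^q)\,\E_{x,\e}\|f(x+\e)-f(x)\|_X^q .
\end{equation}
In particular, $X$ has sharp metric cotype $q$ for every $q>2$.
\end{enumerate}
\end{theorem}

We write $\lesssim$ for an inequality up to a universal factor, and indicate by subscripts any parameters on which the factor may depend. Reflexive spaces with property (1) were first constructed by Brown and Guentner~\cite{BG05}, and the space of~\cite{CL26} has property (1) and finite cotype. Both are coarsely universal, whereas the space of Theorem~\ref{thm:main} is not.

If the host need not be linear, the endpoint $q=2$ is attained as well.

\begin{theorem}\label{thm:metric}
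Every metric space of bounded geometry is coarsely equivalent to a metric space that has sharp metric cotype $2$, with universal constants.
\end{theorem}

After~\cite{CL26}, one might hope to characterize the coarsely universal Banach spaces by the failure of sharp metric cotype. Our method shows that this is impossible.

\begin{theorem}\label{thm:converse}
There is a Banach space that has sharp metric cotype $q$ for no $q\in[2,\infty)$, yet is not coarsely universal and contains no $\ell_p$ with $p>2$ coarsely.
\end{theorem}

\subsection{A nonlinear smoothing and approximation scheme}

The proof of Theorem~\ref{thm:GMN} replaces $f$ by convolutions that are close to $f$ and have small derivatives in the coordinate directions. It is shown in~\cite[Proposition~4.1]{GMN11} that, for convolution kernels that work in all Banach spaces, the product of the two relevant constants is at least of order $\sqrt n$. We therefore allow the smoothed function to depend on $f$ in an arbitrary way, but we require pointwise estimates.

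Let $X$ be a normed space and $f:\Z_m^n\to X$. Put
$$\cE_f(x)=\E_\e\|f(x+\e)-f(x)\|_X .$$
An \emph{$(A,S)$-smoothing} of $f$ consists of a normed space $Y$, a linear operator $T:X\to Y$ of norm at most $1$, and mappings $g,g_1,\ldots,g_n:\Z_m^n\to Y$, with the following properties for all $x\in\Z_m^n$.

\medskip
\noindent\emph{(N) Norming property:} for every $j$,
\begin{equation}\label{eq:N}
\Big\|f\Big(x+\frac m2e_j\Big)-f(x)\Big\|_X\le 2\Big\|Tf\Big(x+\frac m2e_j\Big)-Tf(x)\Big\|_Y .
\end{equation}
\emph{(A) Approximation property:}
\begin{equation}\label{eq:A}
\|g(x)-Tf(x)\|_Y\le A\,\cE_f(x).
\end{equation}
\emph{(S) Smoothing property:}
\begin{equation}\label{eq:S}
\Big(\sum_{j=1}^n\sum_{\pm}\|g(x)-g_j(x\pm e_j)\|_Y^2\Big)^{1/2}\le S\,\cE_f(x).
\end{equation}

In our construction $g(x)$ is a center of the values of $Tf$ on the cube $x+\{-1,0,1\}^n$, and $g_j(x+e_j)$ is a center of its values on the face shared by the cubes at $x$ and $x+2e_j$. Comparing centers of cubes with centers of their parts is an idea of Eskenazis, Mendel and Naor~\cite{EMN19}.

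Joining $x$ to $x+\frac m2e_j$ through $g$ and $g_j$ in alternation gives~\eqref{eq:main} for $q=2$, with $A^2n+S^2m^2$ in place of $n+m^2$. Our $S$ will be unbounded. The next proposition shows that this loss disappears when $q>2$.

\begin{proposition}\label{prop:upgrade}
Let $q>2$ and let $X$ be a normed space satisfying~\eqref{eq:rad}. Suppose that $m$ is divisible by $4$ and that $f:\Z_m^n\to X$ has an $(8,S)$-smoothing with $S=72\log(en)$. Then $f$ satisfies~\eqref{eq:main}, with an implied constant that depends only on $q$ and $C$.
\end{proposition}

The spaces to which we apply Proposition~\ref{prop:upgrade} consist of signed measures on $\M$, normed by a sum of transportation norms at very sparse scales. Sums of this kind go back to Kalton~\cite{Kal04}, and Cheng and Liu~\cite{CL26} obtain cotype by comparing each scale with a smaller one. We make a similar comparison at the scales that are large relative to $n$, where it yields a factorization through $L_1$.

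The new difficulty lies at the scales that are small relative to $n$. There we take for $g$ a trimmed mean, computed separately at each point of $\M$. Its stability rests on a nonlinear treatment of level sets, in the spirit of the cut smoothing of~\cite{CWX26}. Trimming destroys mass, however, and this could be far more expensive than moving the mass a short distance. Bounded geometry resolves the conflict. If the trimmed quantiles are thin enough, then a whole neighborhood of each trimmed point can be discarded with little further loss. This is multiplication by a Lipschitz function, which respects transportation norms.

\subsection{The relation to expanders and some open problems}

A sequence of bounded degree graphs $G_i$ with $|G_i|\to\infty$ is an expander with respect to a metric space if, for all mappings of the $G_i$ into that space, the average squared distance over pairs of vertices is at most a fixed multiple of the average over edges. Such a sequence cannot embed coarsely into the space~\cite{Gro03}. Mendel and Naor~\cite{MN15} ask for a characterization of the metric spaces that admit expanders. Failure of coarse universality is a necessary condition. Theorem~\ref{thm:main} shows that it is not sufficient, even for Banach spaces with sharp metric cotype.

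Sharp metric cotype does retain its consequences for Banach spaces as domains. By~\cite[Proposition~8]{EMN19}, which builds on~\cite{MN08,Nao12}, a Banach space that embeds coarsely, uniformly or quasisymmetrically into the space $X$ of Theorem~\ref{thm:main} has cotype $q$ for all $q>2$. Thus $\ell_3$ does not embed coarsely into $X$, although all bounded geometry subsets of $\ell_\infty$ do. The construction is also equivariant: every countable group acts properly by affine isometries on a Banach space satisfying~\eqref{eq:main}; see Remark~\ref{rem:groups}.

Eskenazis, Mendel and Naor~\cite{EMN19} answered a question of Gromov by proving that Hadamard spaces have sharp metric cotype $2$, and hence are not coarsely universal. They asked whether some space of bounded geometry fails to embed coarsely into every Hadamard space~\cite[Question~9]{EMN19}. We do not settle this question. Theorem~\ref{thm:metric} shows that a positive answer must use more about Hadamard spaces than their sharp metric cotype.

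We also leave the linear endpoint open.

\begin{ques}
Is there a Banach space with sharp metric cotype $2$ that contains every space of bounded geometry coarsely?
\end{ques}

\begin{ques}
Does every Banach space that admits an expander have sharp metric cotype $q$ for some finite $q$?
\end{ques}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $(\M,d)$ be a metric space whose nonzero distances are at least $1$. For a finitely supported $\mu:\M\to\R$ and $r>0$, define
$$\|\mu\|_{(r)}=\max\Big\{\sum_{v\in\M}\mu(v)\varphi(v):\ \varphi:\M\to[-1,1]\text{ is }\tfrac1r\text{-Lipschitz}\Big\}.$$
This norm is nonincreasing in $r$, and it equals the $\ell_1$ norm $\|\mu\|_1$ when $r\le\frac12$. We have $\|\delta_u-\delta_v\|_{(r)}=\min\{2,d(u,v)/r\}$. If $\sum_v\mu(v)=0$ then $\|\mu\|_{(r)}=O(1/r)$ as $r\to\infty$.

A \emph{system of scales} is a finite or infinite sequence $\br=(r_0,r_1,\ldots)$ with $r_0=\frac12$ and $r_k\ge2^kr_{k-1}$ for $k\ge1$. Let $X(\M,\br)$ be the space of finitely supported $\mu$ with $\sum_v\mu(v)=0$, normed by
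$$\|\mu\|=\sum_k\|\mu\|_{(r_k)} .$$
Then
\begin{equation}\label{eq:omega}
\|\delta_u-\delta_v\|=\omega(d(u,v)),\qquad\text{where}\quad \omega(t)=\sum_k\min\{2,t/r_k\}.
\end{equation}
If $\br$ is infinite then $\omega(t)\to\infty$, so $v\mapsto\delta_v-\delta_o$ is a coarse embedding for any base point $o$.

The following two lemmas are proved in Section~\ref{sec:lemmas}. The second is the heart of the matter.

\begin{lemma}\label{lem:cotype}
For every $q>2$, any $\ell_2$-sum of spaces of the form $X(\M,\br)$ satisfies~\eqref{eq:rad} with $C\lesssim_q1$.
\end{lemma}

\begin{lemma}\label{lem:key}
Fix $n\in\N$, an even $m$, and an index $K$ of the system $\br$. Suppose that every ball of radius $r_K$ in $\M$ has at most $\sN$ points, and that $r_k\ge nm^nr_{k-1}$ for every index $k\ge K+2$. Then every $f:\Z_m^n\to X(\M,\br)$ has an $(8,S)$-smoothing with
$$S=9\big(2(K+1)\sN\big)^{K+1}.$$
\end{lemma}

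Smoothings pass to $\ell_2$-sums. Indeed, suppose that $f=(f_i)_i$ takes values in $(\bigoplus_iX_i)_{\ell_2}$ and each $f_i$ has an $(A,S)$-smoothing. Minkowski's inequality gives $(\sum_i\cE_{f_i}^2)^{1/2}\le\cE_f$, so the $\ell_2$-sum of these smoothings is an $(A,S)$-smoothing of $f$. Also, \eqref{eq:main} passes from a normed space to its completion.

We next reduce to a single growth rate. Put $\sN(r)=2\cdot4^r$, and let $\mathcal G$ be the class of metric spaces with integer distances in which every ball of radius $r$ has at most $\sN(r)$ points.

\begin{lemma}\label{lem:growth}
Every metric space $(\M,d)$ of bounded geometry carries a coarsely equivalent metric $d'$ with $(\M,d')\in\mathcal G$, which is invariant under all isometries of $d$.
\end{lemma}

\begin{proof}
Replacing $d$ by $\lceil d\rceil$, we may assume that $d$ is integer valued. Let $b(t)$ be the largest cardinality of a ball of radius $t$, and put $\ell(t)=t+\lceil\log_2b(t)\rceil$. Let $d'$ be the shortest path metric of the complete graph on $\M$ in which the edge $uv$ has length $\ell(d(u,v))$. Then $d\le d'\le\ell\circ d$. For every $u$,
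$$\sum_{v\ne u}4^{-\ell(d(u,v))}\le\sum_{t=1}^\infty 4^{-t}=\frac13 .$$
Summing over all paths that start at $u$ gives $\sum_v4^{-d'(u,v)}\le\sum_{k\ge0}3^{-k}<2$, which implies the required bound on balls.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Starting from $r_0=\frac12$, define recursively
\begin{equation}\label{eq:scales}
S_k=9\big(2(k+1)\sN(r_k)\big)^{k+1},\qquad n_k=\big\lceil e^{S_k}\big\rceil,\qquad r_{k+1}=n_k(6n_k^2)^{n_k}\,r_k .
\end{equation}
Then $\br=(r_k)_{k\ge0}$ is a system of scales, and $S_0=72$. Up to isometry, $\mathcal G$ has countably many finite members. Let $X$ be the $\ell_2$-sum of the spaces $X(\M,\br)$ over all of them. As an $\ell_2$-sum of finite dimensional spaces, $X$ is separable and reflexive.

Let $\M\in\mathcal G$. Its finite subsets belong to $\mathcal G$, so by~\eqref{eq:omega} they embed into $X$ with the common modulus $\omega$. A theorem of Ostrovskii~\cite{Ost12} states that a locally finite metric space embeds coarsely into a Banach space as soon as its finite subsets do so with common moduli. Hence $\M$ embeds coarsely into $X$, and Lemma~\ref{lem:growth} yields assertion (1).

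For assertion (2), fix $q>2$. By Lemma~\ref{lem:cotype}, $X$ satisfies~\eqref{eq:rad} with $C\lesssim_q1$. If $m>6n^2$ then~\eqref{eq:main} follows from Theorem~\ref{thm:GMN}, so assume that $m\le6n^2$. Let $K$ be the largest index with $n_K\le n$, or $K=0$ if there is none. Then
$$S_K\le\max\{72,\log n\}\le72\log(en)\qquad\text{and}\qquad n<n_{K+1}.$$
For $k\ge K+2$ we have $n_{k-1}>n$, and therefore $r_k/r_{k-1}\ge n(6n^2)^n\ge nm^n$. Lemma~\ref{lem:key} now provides an $(8,72\log(en))$-smoothing of every component of $f$, and hence of $f$. Proposition~\ref{prop:upgrade} gives~\eqref{eq:main}. The choice $m=4\lceil n^{1/q}\rceil$ shows that the metric cotype is sharp.
\end{proof}

\begin{remark}\label{rem:groups}
The same proof gives~\eqref{eq:main} for the completion of $X(\M,\br)$, for any $\M\in\mathcal G$. A countable group $G$ has a left-invariant metric with finite balls, which by Lemma~\ref{lem:growth} may be taken in $\mathcal G$. The formula $\gamma\cdot\mu=\gamma_*\mu+\delta_\gamma-\delta_1$ defines an action of $G$ on $X(G,\br)$ by affine isometries, and this action is proper by~\eqref{eq:omega}.
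\end{remark}

\section{Proofs of Lemma~\ref{lem:cotype} and Lemma~\ref{lem:key}}\label{sec:lemmas}

\subsection{Factorization through $L_1$}

The large scales are handled by rounding finitely many test functions at random thresholds.

\begin{lemma}\label{lem:round}
Let $r>0$ and let $\mu_1,\ldots,\mu_L$ be finitely supported functions on $\M$. There is a linear operator $T$ from the finitely supported functions to an $L_1$ space such that $\|T\mu\|_{L_1}\le\|\mu\|_{(r/L)}$ for all $\mu$, and $\|T\mu_i\|_{L_1}\ge\|\mu_i\|_{(r)}$ for all $i$.
\end{lemma}

\begin{proof}
Let $\varphi_i$ attain the maximum that defines $\|\mu_i\|_{(r)}$. For $t\in[-1,1]^L$ and $v\in\M$ put
$$s_t(v)=\big(\sgn(\varphi_i(v)-t_i)\big)_{i=1}^L\in\{-1,1\}^L,$$
where $\sgn0=1$. Give $[-1,1]^L\times\{-1,1\}^L$ the product of normalized Lebesgue measure and counting measure, and define
$$T\mu(t,s)=\sum_{v:\ s_t(v)=s}\mu(v).$$
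Since $\E_t\sgn(a-t_i)=a$ for $|a|\le1$, the integral of $s_i\,T\mu_i(t,s)$ equals $\sum_v\mu_i(v)\varphi_i(v)$. This proves the lower bound.

For the upper bound, note that $\|T\mu\|_{L_1}=\sum_v\mu(v)\psi(v)$, where $\psi(v)=\E_t\sgn T\mu(t,s_t(v))$. We have $|\psi|\le1$ and
$$|\psi(u)-\psi(v)|\le2\,\Prob_t[s_t(u)\ne s_t(v)]\le\sum_{i=1}^L|\varphi_i(u)-\varphi_i(v)|\le\frac Lr\,d(u,v).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cotype}]
Let $\mu_1,\ldots,\mu_L\in X(\M,\br)$. Lemma~\ref{lem:round}, followed by the inequalities of Minkowski and Khintchine in $L_1$, gives
$$\Big(\sum_{j=1}^L\|\mu_j\|_{(r_k)}^2\Big)^{1/2}\lesssim\E_\e\Big\|\sum_{j=1}^L\e_j\mu_j\Big\|_{(r_k/L)} .$$
If $k\ge1$ and $2^k\ge L$, the norm on the right is at most $\|\cdot\|_{(r_{k-1})}$. For the remaining $O(\log(2L))$ values of $k$, it is at most $\|\cdot\|_{(r_0)}$. Summing over $k$, we obtain
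\begin{equation}\label{eq:logcotype}
\Big(\sum_{j=1}^L\|\mu_j\|^2\Big)^{1/2}\lesssim\log(2L)\,\E_\e\Big\|\sum_{j=1}^L\e_j\mu_j\Big\| .
\end{equation}
By Minkowski's inequality, \eqref{eq:logcotype} passes to $\ell_2$-sums. Now arrange $n$ given vectors in decreasing order of norm and apply~\eqref{eq:logcotype} to the first $L$ of them. With Jensen's inequality this gives
$$\|\mu_L\|\lesssim \frac{\log(2L)}{\sqrt L}\,\E_\e\Big\|\sum_{j=1}^n\e_j\mu_j\Big\|.$$
The $q$th powers of the coefficients are summable when $q>2$.
\end{proof}

\subsection{Estimates for trimmed means}

Let $\xi$ be a real random variable with finitely many values, and let $Q_\xi:(0,1)\to\R$ be its nondecreasing quantile function. For $0<\eta\le\frac14$, the trimmed mean of $\xi$ is
$$\tau_\eta(\xi)=\frac1{1-2\eta}\int_\eta^{1-\eta}Q_\xi(u)\,du .$$
It depends only on the law of $\xi$. It satisfies $\tau_\eta(\xi+c)=\tau_\eta(\xi)+c$ and $|\tau_\eta(\xi)|\le2\,\E|\xi|$.

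Our first estimate will give the smoothing property. It uses the elementary fact that if $\phi$ is a function of independent random variables $\zeta_1,\ldots,\zeta_n$, then by orthogonality
\begin{equation}\label{eq:orth}
\sum_{j=1}^n\mathrm{Var}\big(\E[\phi\,|\,\zeta_j]\big)\le\mathrm{Var}(\phi).
\end{equation}

\begin{lemma}\label{lem:stable}
Let $\xi:\{-1,0,1\}^n\to\R$, and let $\xi^{j,\pm}$ be its restriction to the face $\{\e_j=\pm1\}$, with the uniform probability measure. For every $c\in\R$,
$$\Big(\sum_{j=1}^n\sum_\pm\big|\tau_\eta(\xi^{j,\pm})-\tau_\eta(\xi)\big|^2\Big)^{1/2}\le\frac9{\sqrt\eta}\,\E|\xi-c| .$$
\end{lemma}

\begin{proof}
Let $\Theta$ be the continuous function that equals $0$ on $[0,\eta]$, equals $1$ on $[1-\eta,1]$, and is affine in between. It is $2$-Lipschitz. Write $p(t)=\Prob[\xi>t]$ and $p_{j,\pm}(t)=\Prob[\xi^{j,\pm}>t]$. If $U$ is uniform on $[\eta,1-\eta]$, then $Q_\xi(U)$ has mean $\tau_\eta(\xi)$ and exceeds $t$ with probability $\Theta(p(t))$. Hence
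\begin{equation}\label{eq:layers}
\tau_\eta(\xi^{j,\pm})-\tau_\eta(\xi)=\int_\R\big(\Theta(p_{j,\pm}(t))-\Theta(p(t))\big)\,dt .
\end{equation}

Fix $t$. We have $p_{j,\pm}\le3p$ and $1-p_{j,\pm}\le3(1-p)$. So if $\min\{p,1-p\}\le\eta/3$, all the integrands in~\eqref{eq:layers} vanish at $t$. Otherwise $p(1-p)\ge\eta/6$. By~\eqref{eq:orth} we have $\sum_{j,\pm}(p_{j,\pm}-p)^2\le3p(1-p)$, and therefore
$$\Big(\sum_{j,\pm}\big(\Theta(p_{j,\pm})-\Theta(p)\big)^2\Big)^{1/2}\le2\sqrt{3p(1-p)}\le\frac9{\sqrt\eta}\,p(1-p).$$
The lemma follows from Minkowski's inequality, since for an independent copy $\xi'$ of $\xi$,
$$\int_\R p(1-p)\,dt=\frac12\E|\xi-\xi'|\le\E|\xi-c|.\qedhere$$
\end{proof}

The second estimate will give the approximation property. It is the only step of Lemma~\ref{lem:key} that uses the bound on the size of balls.

\begin{lemma}\label{lem:trim}
Let $I\in\N$, and suppose that every ball of radius $R$ in $\M$ has at most $\sN$ points. Put
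\begin{equation}\label{eq:tau}
\eta_i=\frac14(2I\sN)^{1-i}\qquad\text{and}\qquad\tau=\frac1I\sum_{i=1}^I\tau_{\eta_i}.
\end{equation}
Let $F$ be a random finitely supported function on $\M$ that takes finitely many values, and let $\tau(F)$ denote the function $v\mapsto\tau(F(v))$. Then for all $0<r\le R$,
$$\|\tau(F)\|_{(r)}\le4\,\E\|F\|_{(r)}+\frac4I\,\E\|F\|_1 .$$
\end{lemma}

\begin{proof}
Let $V$ be the union of the supports of the values of $F$. After enlarging the probability space, we can write $F(v)=Q_{F(v)}(U_v)$ for $v\in V$, where each $U_v$ is uniform on $(0,1)$. No independence is assumed. Let $G_i(v)$ be the event $\eta_i\le U_v\le1-\eta_i$. These events increase with $i$, and
\begin{equation}\label{eq:tauG}
\tau_{\eta_i}(F(v))=\frac{\E[F(v)\1_{G_i(v)}]}{1-2\eta_i}.
\end{equation}
Monotonicity of the quantile function implies that
\begin{equation}\label{eq:markov}
|F(v)|\le\frac{\E|F(v)|}{\eta_i}\qquad\text{on }G_i(v).
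\end{equation}

For $1\le i\le I$ define a random set and a random cutoff function by
$$B_i=\{u\in V:\ G_{i+1}(u)\text{ fails}\},\qquad\chi_i(v)=\min\Big\{1,\frac{d(v,B_i)}R\Big\},$$
with $\chi_i\equiv1$ if $B_i$ is empty. A union bound over the ball of radius $R$ around $v$ gives
\begin{equation}\label{eq:union}
\Prob[\chi_i(v)<1]\le2\eta_{i+1}\sN=\frac{\eta_i}I .
\end{equation}

For $v\in V$ put $\Delta_i(v)=\E\big[F(v)\big(\1_{G_i(v)}-\chi_i(v)\big)\big]$, and let $\Delta_i=0$ off $V$. The integrand vanishes outside $G_{i+1}(v)$. On $G_i(v)$ we estimate it by~\eqref{eq:markov} and~\eqref{eq:union}. This gives
$$|\Delta_i(v)|\le\E\big[|F(v)|\1_{G_{i+1}(v)\setminus G_i(v)}\big]+\frac1I\,\E|F(v)| .$$
The events $G_{i+1}(v)\setminus G_i(v)$ are disjoint, so $\sum_{i=1}^I\|\Delta_i\|_1\le2\,\E\|F\|_1$.

If $\varphi:\M\to[-1,1]$ is $\frac1r$-Lipschitz and $r\le R$, then $\chi_i\varphi$ takes values in $[-1,1]$ and is $\frac2r$-Lipschitz. Hence $\|\chi_iF\|_{(r)}\le2\|F\|_{(r)}$. By~\eqref{eq:tauG},
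$$\|\tau(F)\|_{(r)}\le\frac2I\sum_{i=1}^I\big(\E\|\chi_iF\|_{(r)}+\|\Delta_i\|_1\big)\le4\,\E\|F\|_{(r)}+\frac4I\,\E\|F\|_1 .\qedhere$$
\end{proof}

\subsection{Combining the scales}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $Y'$ be the space of all finitely supported functions on $\M$, with the norm $\|\mu\|_{Y'}=\sum_{k=0}^K\|\mu\|_{(r_k)}$. Thus
\begin{equation}\label{eq:Y'}
\|\mu\|_1\le\|\mu\|_{Y'}\le(K+1)\|\mu\|_1 .
\end{equation}
For each index $k\ge K+2$, apply Lemma~\ref{lem:round} with $r=r_k$ to the $nm^n$ vectors $f(x+\frac m2e_j)-f(x)$, and call the resulting operator $T_k$. By hypothesis, $\|T_k\mu\|_{L_1}\le\|\mu\|_{(r_{k-1})}$. Let $Y''$ be the $\ell_1$-sum of the target spaces of the $T_k$; it is again an $L_1$ space. Define
$$Y=Y'\oplus_1Y'',\qquad T\mu=(\mu,T''\mu),\qquad T''\mu=(T_k\mu)_{k\ge K+2}.$$
Then $\|T\mu\|_Y\le\|\mu\|$. If $\mu$ is one of the $nm^n$ vectors above, then $\|\mu\|_{(r_k)}\le\|T_k\mu\|_{L_1}$ for $k\ge K+2$. The term of index $K+1$, if present, is at most $\|\mu\|_{Y'}$. This proves~\eqref{eq:N}.

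Let $\tau$ be as in~\eqref{eq:tau}, with $I=K+1$ and $R=r_K$. For a random element $(F',F'')$ of $Y$ with finitely many values, define its center to be $(\tau(F'),\tau_{1/4}(F''))$, where both trimmed means are taken pointwise. The center depends only on the law, and it commutes with translations. Let $g(x)$ be the center of $Tf(x+\e)$. Let $g_j(x)$ be the center of $Tf(x+\e)$ conditioned on $\e_j=0$. Then $g_j(x\pm e_j)$ is the center of $Tf(x+\e)$ conditioned on $\e_j=\pm1$.

Fix $x$ and write $F=f(x+\e)-f(x)$. Summing Lemma~\ref{lem:trim} over $r=r_0,\ldots,r_K$ gives
$$\|\tau(F)\|_{Y'}\le4\,\E\|F\|_{Y'}+4\,\E\|F\|_1\le8\,\E\|F\|_{Y'} .$$
Also $\|\tau_{1/4}(T''F)\|_{Y''}\le2\,\E\|T''F\|_{Y''}$. Hence $\|g(x)-Tf(x)\|_Y\le8\,\E\|TF\|_Y\le8\,\cE_f(x)$, which is~\eqref{eq:A}.

Finally, apply Lemma~\ref{lem:stable} to every coordinate of $F$ and of $T''F$, with $c=0$. By Minkowski's inequality and~\eqref{eq:Y'}, the left hand side of~\eqref{eq:S} is at most
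$$\frac{9I}{\sqrt{\eta_I}}\,\E\|F\|_1+18\,\E\|T''F\|_{Y''}\le18I(2I\sN)^{(I-1)/2}\,\E\|TF\|_Y\le9(2I\sN)^I\,\cE_f(x).\qedhere$$
\end{proof}

\section{Proof of Proposition~\ref{prop:upgrade}}\label{sec:upgrade}

By~\eqref{eq:S}, at any point only a few directions can carry a large derivative of $g$. We convolve $g$ with a kernel that is wide enough to make it almost affine in any few directions, so that~\eqref{eq:rad} applies to them. The error created by this convolution is then estimated separately.

In this section, implied constants may depend on $q$ and $C$. We write $\cE=\cE_f$, and $\|\cdot\|_q$ for the $L_q$ norm with respect to $x\in\Z_m^n$. Put
$$\sE=\big(\E_{x,\e}\|f(x+\e)-f(x)\|_X^q\big)^{1/q},\qquad s=\big\lceil S^{2q/(q-2)}\big\rceil,\qquad\rho=s^2,$$
so that $\|\cE\|_q\le\sE$. We also write
$$\partial_ju(x)=u(x+2e_j)-u(x),\qquad D_j^\pm(x)=\|g(x)-g_j(x\pm e_j)\|_Y .$$

\subsection{An auxiliary convolution}

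Let $W\in\Z^n$ have independent coordinates, with $\Prob[W_j=z]$ proportional to $e^{-|z|/\rho}$. For a function $u$ on $\Z_m^n$ put $\widetilde u(x)=\E\,u(x+2W)$. A shift of $W$ by $\zeta\in\Z^n$ changes its density by a factor of at most $e^{\|\zeta\|_1/\rho}$. Consequently, for $\phi\ge0$, $\|\zeta\|_1\le\rho$ and vector valued $u$,
\begin{equation}\label{eq:quasi}
\widetilde\phi(x+2\zeta)\le e\,\widetilde\phi(x)\qquad\text{and}\qquad\|\partial_j\widetilde u(x)\|\le\frac2\rho\,\E\|u(x+2W)\| .
\end{equation}

Let $J\subseteq\{1,\ldots,n\}$. Take $\zeta$ uniform on $\{-1,0,1\}^J$ and $\xi$ uniform on $\{-1,0,1\}^{J^c}$, independently, and extend both by zero. Then $\xi+\zeta$ and $\xi-\zeta$ are both distributed as $\e$. With the notation $\phi_\e(y)=\|f(y+\e)-f(y)\|_X$, we have
\begin{equation}\label{eq:twostep}
\|f(y+2\zeta)-f(y)\|_X\le\phi_{\xi+\zeta}(y)+\phi_{\xi-\zeta}(y+2\zeta).
\end{equation}

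\begin{lemma}\label{lem:tilde}
For every $x\in\Z_m^n$ we have $\sum_{j=1}^n\|\partial_j\widetilde g(x)\|_Y^q\lesssim\widetilde\cE(x)^q$.
\end{lemma}

\begin{proof}
Let $|J|\le s$, and let $\zeta$ be as above. By~\eqref{eq:twostep} and~\eqref{eq:quasi},
\begin{equation}\label{eq:sparse}
\E_{\zeta,W}\|f(x+2W+2\zeta)-f(x+2W)\|_X\le4\,\widetilde\cE(x).
\end{equation}
The case $J=\{j\}$ gives $\E\|\partial_jf(x+2W)\|_X\le12\,\widetilde\cE(x)$ for all $x$ and $j$. Using both parts of~\eqref{eq:quasi}, we deduce that
\begin{equation}\label{eq:second}
\|\partial_i\partial_j\widetilde f(x')\|_X\le\frac{24e}\rho\,\widetilde\cE(x)\qquad\text{for all }i,j\text{ and all }x'\in x+2\{-1,0,1\}^J .
\end{equation}

Changing one coordinate at a time, we can write
$$\widetilde f(x+2\zeta)-\widetilde f(x)=\sum_{j\in J}\zeta_j\,\partial_j\widetilde f(x^{(j)})$$
with $x^{(j)}\in x+2\{-1,0,1\}^J$. Each difference $\partial_j\widetilde f(x^{(j)})-\partial_j\widetilde f(x)$ is a signed sum of at most $s$ terms of the kind estimated in~\eqref{eq:second}. Since $\rho=s^2$, it follows from~\eqref{eq:sparse} that
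$$\E_\zeta\Big\|\sum_{j\in J}\zeta_j\,\partial_j\widetilde f(x)\Big\|_X\le(4+24e)\,\widetilde\cE(x).$$
By~\eqref{eq:A} and~\eqref{eq:quasi} we have $\|\partial_j\widetilde g(x)\|_Y\le\|\partial_j\widetilde f(x)\|_X+\frac{16}\rho\widetilde\cE(x)$. The cotype inequality~\eqref{eq:rad} therefore gives
\begin{equation}\label{eq:top}
\sum_{j\in J}\|\partial_j\widetilde g(x)\|_Y^q\lesssim\widetilde\cE(x)^q\qquad\text{whenever }|J|\le s .
\end{equation}

On the other hand, $\|\partial_jg(y)\|_Y\le D_j^+(y)+D_j^-(y+2e_j)$, and so $\|\partial_j\widetilde g(x)\|_Y\le\widetilde{D_j^+}(x)+e\,\widetilde{D_j^-}(x)$. By~\eqref{eq:S} and Minkowski's inequality,
$$\Big(\sum_{j=1}^n\|\partial_j\widetilde g(x)\|_Y^2\Big)^{1/2}\le3S\,\widetilde\cE(x).$$
Let $J$ consist of the indices of the $\min\{s,n\}$ largest terms of this sum. For $j\notin J$ we have $\|\partial_j\widetilde g(x)\|_Y\le3S\widetilde\cE(x)/\sqrt s$. Hence
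$$\sum_{j\notin J}\|\partial_j\widetilde g(x)\|_Y^q\le\frac{(3S\,\widetilde\cE(x))^q}{s^{(q-2)/2}}\le\big(3\,\widetilde\cE(x)\big)^q .$$
Together with~\eqref{eq:top}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:displace}
We have $\|g-\widetilde g\|_q\lesssim\rho^2\log(2n)\,\sE$.
\end{lemma}

\begin{proof}
By~\eqref{eq:A}, it suffices to prove the same bound for $f-\widetilde f$. Define $\beta\in(0,1)$ by
$$\frac1\beta=\frac{1+2\cosh(1/\rho)}3\ge1+\frac1{3\rho^2}.$$
Run a random walk on $\Z$ from $0$, with steps uniform in $\{-1,0,1\}$, for an independent number $N$ of steps, where $\Prob[N\ge t]=\beta^t$ for $t=0,1,\ldots$. The law $G$ of its endpoint is symmetric, and it satisfies $G(z)=\frac\beta3(G(z-1)+G(z)+G(z+1))$ for $z\ne0$. This recursion has characteristic roots $e^{\pm1/\rho}$ and $G$ is bounded, so $G(z)=G(0)e^{-|z|/\rho}$.

We may therefore realize $W_1,\ldots,W_n$ by independent such walks, of durations $N_1,\ldots,N_n$. Given the durations, $W$ is a sum of $N_*=\max_jN_j$ independent vectors, the $t$th of which is uniform on $\{-1,0,1\}^{J_t}$ for $J_t=\{j:N_j\ge t\}$. By~\eqref{eq:twostep} and translation invariance, each of them contributes at most $2\sE$ to the $L_q$ norm of $f(x+2W)-f(x)$. Hence
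$$\|f-\widetilde f\|_q\le2\,(\E N_*^q)^{1/q}\,\sE .$$
Since $\Prob[N_*\ge t]\le n\beta^t$, we have $(\E N_*^q)^{1/q}\lesssim\rho^2\log(2n)$.
\end{proof}

\subsection{The remainder}

To estimate $g-\widetilde g$ we pass from exponent $q$ to exponent $2$ by a Mazur map, a device used for Poincar\'e inequalities in~\cite{Mat97}. Put $\theta=q/2$ and $\Phi(y)=\|y\|^{\theta-1}y$ for $y\in Y$. If $a=\|y\|\ge b=\|y'\|$, then
$$\Phi(y)-\Phi(y')=a^{\theta-1}(y-y')+(a^{\theta-1}-b^{\theta-1})y' .$$
The last term has norm at most $a^\theta-b^\theta$, which in turn is at most both $\theta a^{\theta-1}\|y-y'\|$ and $\|\Phi(y)-\Phi(y')\|$. Since $\|y-y'\|\le2a$, we conclude that
\begin{equation}\label{eq:mazur}
2^{-\theta}\|y-y'\|^\theta\le\|\Phi(y)-\Phi(y')\|\le(1+\theta)\,a^{\theta-1}\|y-y'\| .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:upgrade}]
Put $h=g-\widetilde g$ and $h_j=g_j-\widetilde{g_j}$, and write $Tf=(Tf-g)+\widetilde g+h$. By~\eqref{eq:N}, it suffices to bound
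$$\Sigma(u)=\sum_{j=1}^n\E_x\Big\|u\Big(x+\frac m2e_j\Big)-u(x)\Big\|_Y^q$$
for each of the three summands $u$. By~\eqref{eq:A} we have $\Sigma(Tf-g)\lesssim n\sE^q$. Telescoping over $m/4$ steps and using Lemma~\ref{lem:tilde}, we get $\Sigma(\widetilde g)\lesssim m^q\sE^q$.

It remains to treat $h$. Let $w=S(\cE+\widetilde\cE)$, so that $\|w\|_q\le2S\sE$. By~\eqref{eq:S},
$$\sum_{j,\pm}\|h(x)-h_j(x\pm e_j)\|_Y^2\le w(x)^2 .$$
In particular $\|h_j(x\pm e_j)\|_Y\le\|h(x)\|_Y+w(x)$. The right hand inequality in~\eqref{eq:mazur} gives
$$\sum_{j,\pm}\|\Phi(h(x))-\Phi(h_j(x\pm e_j))\|_Y^2\lesssim\big(\|h(x)\|_Y+w(x)\big)^q .$$
Now join $\Phi(h(x))$ to $\Phi(h(x+\frac m2e_j))$ in $m/2$ steps, through $\Phi(h_j(x+e_j))$, $\Phi(h(x+2e_j))$, and so on. The left hand inequality in~\eqref{eq:mazur}, Cauchy--Schwarz and Lemma~\ref{lem:displace} give
$$\Sigma(h)\lesssim m^2\big(\|h\|_q+\|w\|_q\big)^q\lesssim m^2\Lambda^q\,\sE^q,\qquad\text{where }\Lambda=\rho^2\log(2n).$$
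Since $S=72\log(en)$, the number $\Lambda$ is bounded by a constant multiple of a power of $\log(en)$, both depending only on $q$. By Young's inequality,
$$m^2\Lambda^q\le m^q+\Lambda^{q^2/(q-2)}\lesssim m^q+n.\qedhere$$
\end{proof}

\section{The endpoint for metric spaces: Proof of Theorem~\ref{thm:metric}}

By Lemma~\ref{lem:growth} we may assume that $(\M,d)\in\mathcal G$. Let $\br$ be given by~\eqref{eq:scales} and $\omega$ by~\eqref{eq:omega}. The metric $\omega\circ d$ is coarsely equivalent to $d$, and we will show that it has sharp metric cotype $2$.

Fix $m$ divisible by $4$ and $f:\Z_m^n\to\M$. With $j$ uniform in $\{1,\ldots,n\}$, write
$$p(r)=\Prob_{x,\e}\big[d(f(x+\e),f(x))>r\big],\qquad P(r)=\Prob_{x,j}\Big[d\Big(f\Big(x+\frac m2e_j\Big),f(x)\Big)>r\Big].$$

\begin{lemma}\label{lem:tails}
We have $P(0)\lesssim(1+m^2/n)\,p(0)$, and for all $r>0$ and $R\ge20r$,
$$P(R)\lesssim\Big(1+\frac{m^2}n\Big)\Big(p(r)+\frac{r^2\,\sN(2r)}{R^2}\,p(0)\Big).$$
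\end{lemma}

\begin{proof}
Let $p_x(r)=\Prob_\e[d(f(x+\e),f(x))>r]$. Let $\pi_x$ be the law of $f(x+\e)$, and let $\pi_x^j$ be its law conditioned on $\e_j=0$. For a probability measure $\pi$ on $\M$, let $\kappa(\pi)$ be the probability that two independent samples from $\pi$ are at distance greater than $2r$. Then $\kappa(\pi_x)\le2p_x(r)$.

Apply~\eqref{eq:orth} to the indicator of the event $d(f(x+\e),f(x+\e'))>2r$, where $\e'$ is an independent copy of $\e$ and $\zeta_j=(\e_j,\e_j')$. Apply it also to the indicators of the events $f(x+\e)=v$, and sum over $v$. The results are
\begin{equation}\label{eq:two}
\sum_{j,\pm}\big(\kappa(\pi^j_{x\pm e_j})-\kappa(\pi_x)\big)^2\le18\,p_x(r),\qquad\sum_{j,\pm}\big\|\pi^j_{x\pm e_j}-\pi_x\big\|_{\ell_2}^2\le6\,p_x(0).
\end{equation}

Given $x$ and $j$, put $x'=x+\frac m2e_j$ and denote the sequence $\pi_x,\pi^j_{x+e_j},\pi_{x+2e_j},\ldots,\pi_{x'}$ by $\nu_0,\ldots,\nu_{m/2}$. Define
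$$U=\sum_t|\kappa(\nu_{t+1})-\kappa(\nu_t)|,\qquad V=\sum_t\|\nu_{t+1}-\nu_t\|_{\ell_2}.$$
By~\eqref{eq:two} and Cauchy--Schwarz,
\begin{equation}\label{eq:UV}
\E_{x,j}U^2\lesssim\frac{m^2}n\,p(r),\qquad\E_{x,j}V^2\lesssim\frac{m^2}n\,p(0).
\end{equation}
Call $(x,j)$ \emph{good} if $p_x(r),p_{x'}(r)\le\frac1{100}$ and $U\le\frac1{50}$. By Markov's inequality and~\eqref{eq:UV}, the probability that $(x,j)$ is not good is $\lesssim(1+m^2/n)p(r)$.

Suppose that $(x,j)$ is good. Then $\kappa(\nu_t)\le\frac1{25}$ for all $t$, so there are balls $B_t=B(c_t,2r)$ with $\nu_t(B_t)\ge\frac{24}{25}$. Of two consecutive measures, one is at most three times the other. Hence $B_t$ meets $B_{t+1}$. Similarly, $B_0$ meets $B(f(x),r)$ and $B_{m/2}$ meets $B(f(x'),r)$. Thus
\begin{equation}\label{eq:centers}
d(c_t,c_{t+1})\le4r,\qquad d(c_0,f(x))\le3r,\qquad d(c_{m/2},f(x'))\le3r .
\end{equation}
For $r=\frac1{10}$, this forces $f(x)=f(x')$, while $p(r)=p(0)$. The first assertion follows.

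For general $r$, note that if $d(c_t,c_{t'})>4r$ then $B_t$ and $B_{t'}$ are disjoint, and so
$$\|\nu_t-\nu_{t'}\|_{\ell_2}\ge\frac{\nu_t(B_t)-\nu_{t'}(B_t)}{\sqrt{|B_t|}}\ge\frac1{2\sqrt{\sN(2r)}} .$$
Divide the sequence into consecutive stretches, ending each one as soon as $c_t$ is more than $4r$ away from its value at the start of the stretch. There are at most $2\sqrt{\sN(2r)}\,V$ completed stretches, and by~\eqref{eq:centers} each of them moves $c_t$ by at most $8r$. Hence
$$d(f(x),f(x'))\le10r+16r\sqrt{\sN(2r)}\,V .$$
If the left hand side exceeds $R\ge20r$, then $V>R/(32r\sqrt{\sN(2r)})$. The second assertion now follows from~\eqref{eq:UV} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Let $\lambda(t)$ be the number of indices $k$ with $r_k<t$. For integers $t\ge0$ we have
$$\lambda(t)\le\omega(t)\le4\lambda(t),\qquad\lambda(t)^2=\sum_{k\ge0}(2k+1)\1_{\{t>r_k\}} .$$
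By~\eqref{eq:scales}, $r_{k+1}/r_k\ge S_k\ge\max\{20,2^k\sN(r_k)\}$. Also $\sN(2r_k)\le\sN(r_k)^2$. Lemma~\ref{lem:tails} therefore gives
$$P(r_{k+1})\lesssim\Big(1+\frac{m^2}n\Big)\big(p(r_k)+4^{-k}p(0)\big).$$
Since $P(r_0)=P(0)$ and $p(r_0)=p(0)$, we obtain
$$\sum_{k\ge0}(2k+1)P(r_k)\lesssim\Big(1+\frac{m^2}n\Big)\sum_{k\ge0}(2k+1)p(r_k).$$
For $m=4\lceil\sqrt n\rceil$, this is~\eqref{eq:def} for the metric $\omega\circ d$, with $q=2$ and a universal constant $\Gamma$.
\end{proof}

\section{Failure of the converse: Proof of Theorem~\ref{thm:converse}}

We build a space that satisfies~\eqref{eq:main} along one sequence of dimensions and violates it along another. Put $b_0=1$. Given $b_{i-1}$, let $\br^{i}=(r^i_0,\ldots,r^i_i)$ be the finite system of scales
$$r_0^i=\frac12,\qquad r_k^i=2^k\,b_{i-1}^{\,b_{i-1}+1}\,r^i_{k-1}\qquad(1\le k\le i).$$
Choose an integer $a_i\ge(4r_i^i)^i$. Let $\M_i$ be a finite metric space, with nonzero distances at least $1$, that contains isometrically the torus $\Z_m^{a_i}$ with its $\ell_\infty$ metric for every even $m\le a_i$. Then choose an integer $b_i>b_{i-1}$ with
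$$\log b_i\ge9\big(2(i+1)|\M_i|\big)^{i+1}.$$
Let $Z$ be the $\ell_2$-sum of the spaces $Z_i=X(\M_i,\br^i)$, $i\ge1$.

\medskip
\noindent\emph{$Z$ is not coarsely universal.} Let $n=b_l$, and let $m\le n$ be divisible by $4$. For $i\le l$, Lemma~\ref{lem:key} applies to $Z_i$ with $K=i$ and $\sN=|\M_i|$, and gives $S\le\log n$. For $i>l$ we have $r_k^i\ge nm^nr^i_{k-1}$ for all $k\ge1$, so the lemma applies with $K=0$ and $\sN=1$, and gives $S=18$. By Lemma~\ref{lem:cotype} and Proposition~\ref{prop:upgrade}, $Z$ satisfies~\eqref{eq:main} for these $n$ and $m$, for every $q>2$.

Given $p>2$, choose $q\in(2,p)$. For $n=b_l$ with $l$ large, put $m=4\lceil n^{1/q}\rceil\le n$ and consider, as in~\cite{MN08,EMN19}, the mapping
$$\psi_n:\Z_m^n\to\ell_p^n(\mathbb C),\qquad\psi_n(x)=mn^{-1/p}\big(e^{2\pi\mathrm ix_j/m}\big)_{j=1}^n .$$
It satisfies $\|\psi_n(x+\e)-\psi_n(x)\|_p\le2\pi$ and $\|\psi_n(x+\frac m2e_j)-\psi_n(x)\|_p=2mn^{-1/p}$. Suppose that the images of the $\psi_n$ embed coarsely into $Z$ with common moduli $\alpha,\beta$. Then~\eqref{eq:main} gives $\alpha(2mn^{-1/p})\lesssim_q\beta(2\pi)$, which is impossible because $mn^{-1/p}\to\infty$. So neither $\ell_p$ nor a locally finite disjoint union of these images embeds coarsely into $Z$.

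\medskip
\noindent\emph{$Z$ has no sharp metric cotype.} Fix $q\in[2,\infty)$. Suppose that for every $n$, inequality~\eqref{eq:def} holds in $Z$ for some even $m\le Bn^{1/q}$, where $\Gamma$ and $B$ do not depend on $n$. Take $n=a_i$ with $i$ large. Since $m\ge n^{1/q}/\Gamma$, we have $4r_i^i\le m\le a_i$. Define $f:\Z_m^n\to Z_i$ by $f(x)=\delta_x-\delta_0$. By~\eqref{eq:omega},
$$\|f(x+\e)-f(x)\|\le4\qquad\text{and}\qquad\Big\|f\Big(x+\frac m2e_j\Big)-f(x)\Big\|=2(i+1).$$
Then~\eqref{eq:def} gives $2(i+1)\le4\Gamma B$, which fails for large $i$.\qed

\end{document}
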